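\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{propintro}[thmintro]{Proposition}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ie}{\otimes_{i,\varepsilon}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Prob}{Prob}

\title{Local reflexivity does not imply exactness}
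\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated group whose reduced $C^*$-algebra is locally reflexive but not exact. Thus Kirchberg's theorem that exact $C^*$-algebras are locally reflexive has no converse. For this group, we also show that the difference between Kirchberg's tensor product $\ie$ and the minimal one is invisible in representations disjoint from the regular representation.
\end{abstract}

\maketitle

\section{Introduction}

Several regularity properties of a $C^*$-algebra $A$ say that the minimal tensor product is compatible with some other operation. For example, $A$ is \emph{exact} if $A\otimes-$ preserves short exact sequences, and $A$ is \emph{locally reflexive} if $A^{**}\otimes B$ embeds canonically into $(A\otimes B)^{**}$ for every $C^*$-algebra $B$.

Conditions of the second kind go back to Archbold and Batty \cite{AB80}. Effros and Haagerup \cite{EH85} related them to the principle of local reflexivity for Banach spaces and to lifting problems, and they showed that $C^*(F_2)$ is not locally reflexive. A deep theorem of Kirchberg \cite{Kir94,Kir95} states that every exact $C^*$-algebra is locally reflexive. Whether the converse holds is a long-standing problem, see \cite[Ch.\,9--10]{BO08} and \cite[Ch.\,18]{Pis03}.

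The converse fails for operator spaces, since preduals of von Neumann algebras are locally reflexive \cite{EJR00}. For $C^*$-algebras, the results we know of point the other way. A locally reflexive $C^*$-algebra is exact if it has the weak expectation property \cite{EOR01}, if its bidual is weakly exact \cite{Oza07}, or if it is a uniform Roe algebra \cite{Sak20}. In a similar spirit, Fu, Li and Zhang \cite{FLZ26} recently deduced exactness of a discrete group from the local lifting property of its full $C^*$-algebra.

In this article we show that the converse fails for reduced group $C^*$-algebras. Kranz and Siebenand \cite{KS21} work with Kirchberg's tensor product $\ie$, which is computed by enlarging the first factor to an injective algebra and which agrees with $\otimes$ for all second factors exactly when the first factor is exact. For groups, they carry out the corresponding enlargement with $G$-injective algebras such as $\ell^\infty(G)$. Our proof involves a similar enlargement, for representations rather than norms: a representation of $C^*_r(G)\otimes B$ sits inside a covariant representation of $\ell^\infty(\N\times G)$ which commutes with $B$, and there it can be decomposed according to the geometry of $G$. Our groups come from the following theorem of Osajda.

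\begin{thmintro}[{\cite[Thm.\,2.7]{Osa20}}]\label{thm:osajda}
Let $\Theta_1,\Theta_2,\dots$ be finite connected graphs of uniformly bounded degree whose girths $\gamma_k$ tend to infinity and satisfy $\sup_k\diam(\Theta_k)/\gamma_k<\infty$. Let $0<\lambda\leq 1/6$. After passing to a subsequence, there is a reduced labelling of $\bigsqcup_k\Theta_k$ by a finite set such that no path of length at least $\lambda\gamma_k$ in $\Theta_k$ has the same label as another path in $\bigsqcup_k\Theta_k$.
\end{thmintro}

A small refinement of this labelling gives our main result.

\begin{thmintro}[Theorem \ref{thm:main}]
Let $(\Theta_k)$ be a sequence of graphs as in Theorem \ref{thm:osajda}. Then a subsequence embeds isometrically into the Cayley graph of a finitely generated group $G$ such that $C^*_r(G)$ is locally reflexive.
\end{thmintro}

Choosing the graphs to be expanders answers the question.

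\begin{corintro}[Corollary \ref{cor:main}]
There is a finitely generated torsion-free group $G$ such that $C^*_r(G)$ is simple and locally reflexive, but not exact.
\end{corintro}

The proof also tells us where exactness fails.

\begin{propintro}[Proposition \ref{prop:ie}]
Let $G$ be as above and let $B$ be a unital $C^*$-algebra. A representation of $C^*_r(G)\ie B$ factors through $C^*_r(G)\otimes B$ if its restriction to $G$ is disjoint from the regular representation.
\end{propintro}

The idea of the proof is as follows. The only non-amenable part of the action of $G$ on $\beta G$ comes from vectors that spread out over large copies of the graphs $\Theta_k$. Equal words occur far apart in these graphs, so such vectors have uniformly square-summable matrix coefficients. The resulting representations therefore extend normally to the group von Neumann algebra, and they do so compatibly with the minimal tensor product. All other representations are controlled by an injective von Neumann algebra.

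Several of our tools are adapted from earlier work. The colouring in Lemma \ref{lem:colour} follows \cite{AGHR02} and \cite[Sec.\,2.2]{Osa20}, where closely related repetitions are excluded. Averaging along geodesics in Lemma \ref{lem:amenable} is modelled on boundary amenability of hyperbolic groups \cite{Ada94}; see \cite{KOO24} for boundary actions of graphical small cancellation groups. The greedy removal of balls in Lemma \ref{lem:tiles} is familiar from metric sparsification \cite{CTWY08,BNSWW13}. The passage from amenability to injectivity is due to Anantharaman-Delaroche \cite{AD79}.

\section{Preliminaries}\label{sec:prelim}

This section collects the results on tensor products and small cancellation that we use. Our general reference for $C^*$-algebras is \cite{BO08}.

We write $\odot$, $\otimes$ and $\otimes_{\max}$ for the algebraic, minimal and maximal tensor product. Representations of unital $C^*$-algebras are unital. A representation of $A\odot B$ is written as $\pi\times\sigma$, where $\pi$ and $\sigma$ are commuting representations of $A$ and $B$.

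A unital $C^*$-algebra $A$ is \emph{locally reflexive} if for every finite-dimensional operator system $E\subseteq A^{**}$, the inclusion is a point-weak$^*$ limit of contractive completely positive maps $E\to A$. This holds if and only if the canonical map $A^{**}\odot B\to(A\otimes B)^{**}$ is continuous for the minimal norm for every $B$ \cite{EH85}, \cite[Prop.\,9.2.5]{BO08}. Since a tensor involves only finitely many elements of $B$, it is enough to consider separable unital $B$.

We call a representation $\pi\times\sigma$ of $A\otimes B$ \emph{extendable} if $\pi^{**}\times\sigma$ is contractive for the minimal norm on $A^{**}\odot B$, where $\pi^{**}$ is the normal extension of $\pi$. Extendability passes to direct sums and subrepresentations. Hence $A$ is locally reflexive if every cyclic representation of $A\otimes B$ is extendable for every separable unital $B$.

We use the following facts about injective von Neumann algebras \cite{Con76}, \cite[Sec.\,3.8, Sec.\,9.3]{BO08}. A von Neumann algebra is injective if it is of type I or if it is generated by a nuclear $C^*$-algebra. It is injective if and only if its commutant is. An injective von Neumann algebra $M\subseteq\cB(H)$ is semidiscrete, so that the product map $M\odot M'\to\cB(H)$ is contractive for the minimal norm. Consequently, $\pi\times\sigma$ is extendable in each of the following cases:
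\begin{enumerate}
\item[(E1)] It is the restriction of a representation of $N\otimes B$ which is normal on $N$, where $N$ is a von Neumann algebra containing $A$ as a unital subalgebra.
\item[(E2)] There is an injective von Neumann algebra $M$ with $\pi(A)\subseteq M\subseteq\sigma(B)'$.
\end{enumerate}

For $A\subseteq\cB(H)$, Kirchberg's tensor product $A\ie B$ is the closure of $A\odot B$ in $\cB(H)\otimes_{\max}B$. It is functorial in both variables, and $A\ie-$ is the smallest exact completion of $A\odot-$ \cite[Sec.\,3]{KS21}. In particular, $A$ is exact if and only if $A\ie-=A\otimes-$. By \cite[Cor.\,1.2]{Kir94}, we always have $A\ie C^*(F_\infty)=A\otimes C^*(F_\infty)$.

For a discrete group $G$, we realize $C^*_r(G)$ and its weak closure $L(G)$ by the right regular representation $(u_g\xi)(x)=\xi(xg)$ on $\ell^2(G)$. Then $u_gfu_g^*=f(\,\cdot\,g)$ for $f\in\ell^\infty(G)$. Accordingly, $G$ acts on $\beta G$ from the right.

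Paths in graphs are always without backtracking. A \emph{labelling} of a graph $\Theta$ by a set $S$ assigns to each edge an orientation and an element of $S$. It is \emph{reduced} if the label of every path is a reduced word. The associated group $G$ is generated by $S$, and its relations are the labels of the simple closed paths in $\Theta$. We denote by $\Gamma$ its Cayley graph, with an edge labelled $s$ from $x$ to $xs$, by $d$ the metric of $\Gamma$, and by $|g|$ the word length.

Suppose that $\Theta=\bigsqcup_k\Theta_k$ is labelled as in Theorem \ref{thm:osajda}. Then it satisfies the graphical $C'(\lambda)$-condition, and the following statements hold.
\begin{enumerate}
\item[(S1)] Every label-preserving graph map $\Theta_k\to\Gamma$ is an isometric embedding with convex image \cite[Lem.\,2.15]{GS18}.
\item[(S2)] Every simple closed path in $\Gamma$ bounds a disc diagram in which each face $\Pi$ is labelled by a simple closed path in $\Theta$, and each interior arc of $\partial\Pi$ has length less than $\lambda|\partial\Pi|$ \cite[Lem.\,2.4]{GS18}.
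\item[(S3)] Split the boundary of such a diagram into two paths, its \emph{sides}. Assume that a face has at least four interior arcs whenever it has exactly one exterior arc and this arc is contained in one side. Then the diagram is a \emph{ladder}: its faces form a chain $\Pi_1,\dots,\Pi_q$ leading from one corner to the other, consecutive faces share an arc joining the two sides, and there are no other interior arcs. The case $q=1$ is allowed. This is Strebel's classification of bigons \cite[Thm.\,35]{Str90}, \cite[Thm.\,2.12]{GS18}.
\end{enumerate}

\section{Relators and geodesics}\label{sec:geometry}

In this section we construct the group and establish the geometric statements needed later. We begin with a colouring lemma.

\begin{lem}\label{lem:colour}
For every $\Delta\in\N$ there is $L\in\N$ such that every finite graph of degree at most $\Delta$ has a vertex colouring $c$ with $L$ colours and the following property. If $(v_1,\dots,v_m)$ and $(w_1,\dots,w_m)$ are simple paths with $d(v_1,w_1)\leq 4m$ and $v_j\neq w_j$ for all $j$, then $c(v_j)\neq c(w_j)$ for some $j$.
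\end{lem}

\begin{proof}
Put $N=2(\Delta+1)^6$ and $L=(16N)^2$, and colour the vertices independently and uniformly at random. To each pair of paths as in the statement we associate the event that $c(v_j)=c(w_j)$ for all $j$, and we call $m$ its size. The multigraph with edges $\{v_j,w_j\}$ has no loops and degree at most two, so it contains a forest with at least $m/2$ edges. The event therefore has probability at most $L^{-m/2}=(16N)^{-m}$.

A given vertex occurs in at most $2m\Delta^{2m}(\Delta+1)^{4m}\leq N^m$ events of size $m$. Hence an event of size $m$ shares a vertex with at most $2mN^{n}$ events of size $n$. For $t_m=(4N)^{-m}$ we have
\[
t_m\prod_{n\geq1}(1-t_n)^{2mN^n}\geq t_m\Big(1-\sum_{n\geq 1}4^{-n}\Big)^{2m}\geq(16N)^{-m}.
\]
By the Lov\'asz local lemma \cite[Lem.\,5.1.1]{AS08}, there is a colouring for which none of the events occurs.
\end{proof}

Fix graphs $\Theta_k$ as in Theorem \ref{thm:osajda}, with $\gamma_k\geq100$, and label a subsequence using $\lambda=1/50$. Colour each $\Theta_k$ as in Lemma \ref{lem:colour}. Replace the label of each edge by the triple consisting of its old label and the colours of its initial and terminal vertex. The new labelling still uses a finite set $S$ and still satisfies the conclusion of Theorem \ref{thm:osajda}. In addition, the label of a non-trivial path now determines the colours of its vertices. \emph{For the rest of the article, $G$ denotes the group associated to this labelling.}

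A \emph{relator} is the image $R$ of a label-preserving map $\Theta_k\to\Gamma$, and we write $\gamma(R)=\gamma_k$. Left translations permute the relators. For each $D$, only finitely many relators with $\gamma(R)\leq D$ contain a given vertex. By (S1), a geodesic meets a relator in a subpath or not at all.

\begin{lem}\label{lem:relators}
Let $R$ and $R'$ be relators.
\begin{enumerate}
\item If $R$ and $R'$ share a path of length at least $\min\{\gamma(R),\gamma(R')\}/50$, then $R=R'$.
\item For $g\in G$, distinct points of $R_g=\{y\in R: yg\in R\}$ have distance greater than $4|g|$. If $|g|\geq\gamma(R)/50$, then $R_g$ has at most one point.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the label of the path is read at only one place in $\bigsqcup_k\Theta_k$. Thus $R$ and $R'$ are images of the same connected graph under label-preserving maps that agree at a vertex, and such maps are equal.

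In (2) we may assume $g\neq1$. Fix a geodesic word for $g$. By convexity, the path with this label starting at any $y\in R_g$ lies in $R$. Distinct points $y,y'\in R_g$ thus give two simple paths in $R$ with the same label whose $j$-th vertices differ for every $j$. Lemma \ref{lem:colour} shows that $d(y,y')>4|g|$, and Theorem \ref{thm:osajda} shows that $|g|<\gamma(R)/50$.
\end{proof}

For each $x\neq1$ choose an edge from $x$ to a vertex closer to $1$. Following these edges gives a geodesic $\alpha_x$ from $x$ to $1$. If $y$ lies on $\alpha_x$, then $\alpha_y$ is the part of $\alpha_x$ starting at $y$. In particular, two such geodesics coincide from their first common vertex on.

\begin{lem}\label{lem:ladder}
Let $x$ and $x'$ be adjacent, let $w$ be the first common vertex of $\alpha_x$ and $\alpha_{x'}$, and assume $d(x,w)\geq2$. Then the parts of $\alpha_x$ and $\alpha_{x'}$ up to $w$ are concatenations $p_1\cdots p_q$ and $p_1'\cdots p_q'$ such that, for each $j$, both $p_j$ and $p_j'$ lie in a common relator $R_j$ and
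\[
|p_j|,|p_j'|\geq\gamma(R_j)/3,\qquad |p_j'|\leq2|p_j|.
\]
\end{lem}

\begin{proof}
The edge from $x'$ to $x$ and the two geodesics to $w$ form a simple closed path. Fill it with a diagram as in (S2), and split its boundary at $x'$ and $w$. One side is a geodesic and the other is an edge followed by a geodesic. So an exterior arc of a face $\Pi$ which lies in one side has length at most $|\partial\Pi|/2+1$. If it is the only exterior arc of $\Pi$, then the rest of $\partial\Pi$ cannot be covered by three interior arcs, because $|\partial\Pi|\geq100$. By (S3), the diagram is a ladder $\Pi_1,\dots,\Pi_q$.

Let $\ell_j=|\partial\Pi_j|$. The boundary of $\Pi_j$ lies in a relator $R_j$ with $\gamma(R_j)\leq\ell_j$. It consists of a subpath $p_j$ of $\alpha_x$, a subpath $p_j'$ of $\alpha_{x'}$, at most two interior arcs and, if $j=1$, the edge from $x'$ to $x$. Since $p_j$ and $p_j'$ are geodesics, each has length at most $\ell_j/2$. Hence each has length at least $\ell_j/2-2\ell_j/50-1\geq\ell_j/3$.
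\end{proof}

We say that a relator $R$ is \emph{long} on a geodesic if it contains a subpath of length at least $\gamma(R)/4$. Let $P$ be the set of those $x\in G$ for which some relator $R(x)$ contains an initial segment of $\alpha_x$ of length at least $\gamma(R(x))/4$. By Lemma \ref{lem:relators}, the relator $R(x)$ is unique. For $D\in\N$ we put
\[
P_D=\{x\in P:\gamma(R(x))\geq D\}.
\]

\begin{lem}\label{lem:separation}
If $x,y\in P_D$ satisfy $d(x,y)\leq n$ and $D\geq20\cdot4^n$, then $R(x)=R(y)$.
\end{lem}

\begin{proof}
Put $R=R(x)$. For $a\geq1$, say that $R$ is \emph{$(a,\ell)$-visible} from $v\in G$ if $\alpha_v$ has a subpath $p$ in $R$ of length at least $\ell$ which begins within distance $a$ of $v$. Assume that this holds and that
\[
\ell\leq\gamma(R)/3,\qquad\ell-2a\geq\gamma(R)/50.
\]
We show that $R$ is $(4a,\ell-2a)$-visible from every neighbour $v'$ of $v$.

Let $w$ be the first common vertex of $\alpha_v$ and $\alpha_{v'}$. If $d(v,w)\leq2a$, then the part of $p$ which lies on $\alpha_w$ has length at least $\ell-2a$ and begins within distance $2a+1\leq4a$ of $v'$. Otherwise we apply Lemma \ref{lem:ladder} and parametrize $\alpha_v$ by the distance from $v$. There is a segment $p_j=[t_0,t_1]$ with $t_0\leq2a<t_1$, and $p$ contains $[a,\ell]$. If $t_1\leq\ell$, the overlap of $p_j$ and $p$ has length at least
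\[
\min\{t_1-t_0,\,t_1-a\}\geq|p_j|/2\geq\gamma(R_j)/6.
\]
If $t_1>\ell$, it has length at least $\ell-2a\geq\gamma(R)/50$. In both cases $R_j=R$. Now $p_j'$ lies in $R$, has length at least $\gamma(R)/3\geq\ell$ and begins within distance $2t_0\leq4a$ of $v'$. This proves the assertion.

The relator $R$ is $(1,\gamma(R)/4)$-visible from $x$. Applying the assertion at most $n$ times decreases $\ell$ by at most $4^n\leq\gamma(R)/20$. Hence $R$ is $(4^n,\gamma(R)/5)$-visible from $y$. On the other hand, $R(y)$ contains the initial segment of $\alpha_y$ of length $\gamma(R(y))/4$. So $R$ and $R(y)$ share a path of length at least $\min\{\gamma(R),\gamma(R(y))\}/5$, and they are equal.
\end{proof}

Taking closures in $\beta G$, we define
\[
P_\infty=\bigcap_{D}\overline{P_D},\qquad\Omega=\beta G\setminus\bigcup_{g\in G}P_\infty g.
\]
Then $\Omega$ is a $G$-invariant Borel set. The next lemma says that the action on $\Omega$ is amenable in the Borel sense.

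\begin{lem}\label{lem:amenable}
There are Borel maps $\Omega\to\Prob(G)$, $\omega\mapsto m_n^\omega$, such that
\[
\lim_{n\to\infty}\sum_{g\in G}\big|m_n^\omega(g)-m_n^{\omega s}(s^{-1}g)\big|=0\qquad(\omega\in\Omega,\ s\in S).
\]
\end{lem}

\begin{proof}
We view $\alpha_x$ as an infinite sequence of vertices which stays at $1$ once it gets there. For $\omega\in\beta G$, let $\alpha_\omega$ be the pointwise limit of $x^{-1}\alpha_x$ as $x\to\omega$. It is a geodesic starting at $1$, either infinite or eventually constant, and each of its vertices depends continuously on $\omega$.

By Lemma \ref{lem:relators}, the relators which are long on $\alpha_\omega$ enter $\alpha_\omega$ at pairwise different vertices. If there are infinitely many of them, let $F_1(\omega),F_2(\omega),\dots$ be their vertex sets in the order of entry. Otherwise let $F_j(\omega)=\{\alpha_\omega(j)\}$. These finite sets are Borel functions of $\omega$. We define $m_n^\omega$ to be the average of the uniform probability measures on $F_1(\omega),\dots,F_n(\omega)$. It suffices to show that, for $\omega\in\Omega$ and $s\in S$, the sequences $(F_j(\omega))_j$ and $(sF_j(\omega s))_j$ agree after deleting finitely many initial terms from each.

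Note that $s\alpha_{\omega s}$ is the limit of $x^{-1}\alpha_{xs}$ as $x\to\omega$. Let $w(x)$ be the first common vertex of $\alpha_x$ and $\alpha_{xs}$. If $d(x,w(x))$ is bounded along $\omega$, then $\alpha_\omega$ and $s\alpha_{\omega s}$ have a common tail. The long relators entering after the beginning of this tail are the same for both geodesics, and the assertion follows.

Now assume that $d(x,w(x))\to\infty$ along $\omega$, and apply Lemma \ref{lem:ladder} to $x$ and $xs$. We show by induction on $j$ that $p_j=p_j(x)$ exists for $\omega$-almost all $x$ and that $|p_j(x)|$ and $\gamma(R_j(x))$ are bounded along $\omega$. Suppose this is known for all smaller indices. Then $p_j(x)$ exists almost everywhere, since $d(x,w(x))\to\infty$, and it begins at $xg$ for some fixed $g\in G$. We have $xg\in P$ and $R(xg)=R_j(x)$. As $\omega g\notin P_\infty$, the girth $\gamma(R_j(x))$ is bounded along $\omega$, and hence so is $|p_j(x)|\leq\diam R_j(x)$.

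It follows that $x^{-1}R_j(x)$, $x^{-1}p_j(x)$ and $x^{-1}p_j'(x)$ are almost everywhere constant. Denote their values by $R_j$, $p_j$ and $p_j'$. Then $\alpha_\omega=p_1p_2\cdots$ and $s\alpha_{\omega s}=p_1'p_2'\cdots$. Every $R_j$ is long on both rays. A relator $R\neq R_j$ contains neither $p_j$ nor $p_j'$, and it meets each of them in length less than $\gamma(R)/50$. A relator different from all $R_j$ therefore meets each ray in length less than $2\gamma(R)/50$, so it is not long. Thus, on both rays, the long relators in the order of entry are $R_1,R_2,\dots$ with repetitions deleted. There are infinitely many of them because relators are finite. Hence $F_j(\omega)=sF_j(\omega s)$ for all $j$.
\end{proof}

The last lemma of this section deals with measures on a single relator. A \emph{tile} is a subset of a relator $R$ which is contained in a ball of $R$ of radius at most $\gamma(R)/10$. Such a ball is a convex subtree of $R$. Since the labelling is reduced, every tile embeds isometrically into the free group $F(S)$.

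\begin{lem}\label{lem:tiles}
Let $r\in\N$ and $\varepsilon>0$, and put $C=(1+r+r/\varepsilon)^{1/2}$. Let $V$ be a set of vertices of a relator $R$ and let $\mu$ be a finite positive measure on $V$. Then there are disjoint subsets $T,U\subseteq V$ such that
\begin{enumerate}
\item $\mu(V\setminus(T\cup U))\leq\varepsilon\mu(V)$;
\item $T$ is a union of tiles whose pairwise distances are greater than $r$;
\item the function $\psi(g)=\sum_{y\in U\cap Ug^{-1}}\mu(y)^{1/2}\mu(yg)^{1/2}$ on $G$ satisfies $\|\psi\|_2\leq C\mu(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\gamma=\gamma(R)$ and denote by $B(y,n)$ the closed balls in $R$. Start with $U=V$. Suppose that there are $y\in R$ and an integer $0\leq n\leq\gamma/10$ with
\[
0<\mu(U\cap B(y,n))\quad\text{and}\quad\mu(U\cap B(y,n+r))\leq(1+\varepsilon)\mu(U\cap B(y,n)).
\]
In this case we select the tile $U\cap B(y,n)$ and replace $U$ by $U\setminus B(y,n+r)$. We repeat this step as long as possible. The process stops because $V$ is finite. If $T$ is the union of the selected tiles, then (1) and (2) hold by construction.

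Let $\nu$ be the restriction of $\mu$ to the final set $U$. Then $\nu(B(y,n+r))\geq(1+\varepsilon)\nu(B(y,n))$ for all $y\in R$ and $n\leq\gamma/10$. By iteration,
\begin{equation}\label{eq:growth}
\nu(B(y,n))\leq(1+\varepsilon)^{-\lfloor n/r\rfloor}\nu(B(y,2n))\qquad(y\in R,\ n<\gamma/50).
\end{equation}
In the following sums we omit the points with $\nu(y)=0$. Let $|g|=n<\gamma/50$. By Lemma \ref{lem:relators}, the balls $B(y,2n)$ with $y\in R_g$ are pairwise disjoint. The Cauchy--Schwarz inequality gives
\[
\psi(g)^2\leq\sum_{y\in R_g}\nu(B(y,2n))\cdot\sum_{y\in R_g}\frac{\nu(y)\nu(yg)}{\nu(B(y,2n))}\leq\nu(R)\sum_{y\in R_g}\frac{\nu(y)\nu(yg)}{\nu(B(y,2n))}.
\]
Summing over $g$ and using \eqref{eq:growth}, we obtain
\[
\sum_{|g|=n}\psi(g)^2\leq\nu(R)\sum_{y\in R}\nu(y)\frac{\nu(B(y,n))}{\nu(B(y,2n))}\leq(1+\varepsilon)^{-\lfloor n/r\rfloor}\nu(R)^2.
\]
For $|g|\geq\gamma/50$, the sum defining $\psi(g)$ has at most one term. Therefore
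\[
\sum_{|g|\geq\gamma/50}\psi(g)^2\leq\sum_{y,y'\in R}\nu(y)\nu(y')=\nu(R)^2.
\]
Since $\sum_{n\geq0}(1+\varepsilon)^{-\lfloor n/r\rfloor}=r+r/\varepsilon$, this proves (3).
\end{proof}

\section{Application to tensor products}\label{sec:tensor}

Let $B$ be a separable unital $C^*$-algebra, represented faithfully and with infinite multiplicity on a Hilbert space $K$. Fix a free ultrafilter $\cU$ on $\N$ and let $\cH$ be the Hilbert space ultrapower of $\ell^2(G,K)$ along $\cU$. Every state on $C^*_r(G)\otimes B$ is the weak$^*$ limit of a sequence of vector states of $\ell^2(G,K)$. Hence every cyclic representation of $C^*_r(G)\otimes B$ is equivalent to a subrepresentation of $\cH$.

The product $\prod_{i\in\N}\cB(\ell^2(G))$ acts on $\cH$ and commutes with $B$. In particular, the unitaries $u_g$ and the algebra $\cL=\ell^\infty(\N\times G)$ form a covariant representation on $\cH$ which commutes with $B$. We regard $\ell^\infty(G)$ as the subalgebra of constant sequences in $\cL$. For a sequence $T=(T_i)$ of subsets of $G$, we write $1_T\in\cL$ for the corresponding projection.

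\begin{thm}\label{thm:decomposition}
There is a decomposition $\cH=\cH_t\oplus\cH_a$ into subspaces which are invariant under $\cL$, $G$ and $B$ and which have the following properties:
\begin{enumerate}
\item The representation of $C^*_r(G)\otimes B$ on $\cH_t$ extends to a representation of $L(G)\otimes B$ which is normal on $L(G)$.
\item The von Neumann algebra $\cM\subseteq\cB(\cH_a)$ generated by $\cL$ and the unitaries $u_g$ is injective.
\end{enumerate}
\end{thm}

\begin{proof}
Call a vector in $\cH$ \emph{tame} if it is represented by a bounded sequence $(\xi_i)$ with the following two properties. First, $\xi_i$ is supported in $P_{D_i}$, where $\lim_\cU D_i=\infty$. Second, the functions
\[
\psi_i(g)=\sum_{\substack{x,\,xg\in P\\ R(x)=R(xg)}}\|\xi_i(x)\|\,\|\xi_i(xg)\|
\]
form a bounded sequence in $\ell^2(G)$. Elements of $\cL$ and of $B$ map tame vectors to tame vectors. Let $\cH_t$ be the closed linear span of the vectors $u_g\xi$ with $g\in G$ and $\xi$ tame, and let $\cH_a$ be its orthogonal complement. Both spaces are invariant under $\cL$, $G$ and $B$. We divide the rest of the proof into four claims.

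\begin{claim}
Statement \textup{(1)} holds.
\end{claim}

Let $\xi=(\xi_i)$ be tame and put $c=\sup_i\|\psi_i\|_2$. For a relator $R$, let $\xi_i^R$ be the restriction of $\xi_i$ to $\{x\in P:R(x)=R\}$. The formula
\[
\varphi_i(z)=\sum_R\langle z\xi_i^R,\xi_i^R\rangle
\]
defines a positive functional of norm $\|\xi_i\|^2$ on $L(G)\otimes B\subseteq\cB(\ell^2(G,K))$. We have $|\varphi_i(u_g\otimes b)|\leq\|b\|\psi_i(g)$. The Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:L2}
|\varphi_i(a\otimes b)|\leq c\,\|a\delta_1\|_2\,\|b\|
\end{equation}
for $a$ in the group ring. Since $\varphi_i(\,\cdot\,\otimes b)$ is normal, Kaplansky's density theorem extends \eqref{eq:L2} to all $a\in L(G)$.

Let $\varphi$ be the weak$^*$ limit of $(\varphi_i)$ along $\cU$. This is a positive functional on $L(G)\otimes B$ which again satisfies \eqref{eq:L2}. Hence $\varphi(\,\cdot\,\otimes b)$ is normal for every $b\in B$, and the GNS representation of $\varphi$ is normal on $L(G)$. In particular, its GNS vector is cyclic for $C^*_r(G)\otimes B$.

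If $D_i\geq20\cdot4^{|g|}$, then Lemma \ref{lem:separation} shows that $\langle(u_g\otimes b)\xi_i^R,\xi_i^{R'}\rangle=0$ for $R\neq R'$. In this case $\varphi_i(u_g\otimes b)=\langle(u_g\otimes b)\xi_i,\xi_i\rangle$. Thus $\varphi$ restricts to the vector functional of $\xi$ on $C^*_r(G)\otimes B$, and the cyclic subrepresentation generated by $\xi$ has the property required in (1). The representation on $\cH_t$ is equivalent to a subrepresentation of the direct sum of these cyclic representations. By normality, a subspace of this direct sum is invariant under $L(G)$ if it is invariant under $C^*_r(G)$. This proves the claim.

\medskip

From now on, all operators act on $\cH_a$. The representation of $\ell^\infty(G)=C(\beta G)$ extends canonically, and hence equivariantly, to the bounded Borel functions on $\beta G$. Let $e_0=\inf_D1_{P_D}$ be the spectral projection of $P_\infty$ and let $e=\bigvee_gu_ge_0u_g^*$. Then $e$ is the central support of $e_0$ in $\cM$, and $1-e$ is the spectral projection of $\Omega$.

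\begin{claim}
The von Neumann algebra $\cM'(1-e)$ is injective.
\end{claim}

We work on $(1-e)\cH_a$. Let $\cZ$ be the abelian von Neumann algebra generated by $\cL$ on this space. Let $f_{n,g}\in\cZ$ be the operator given by the function $\omega\mapsto m_n^\omega(g)$ from Lemma \ref{lem:amenable}. Since $\sum_gf_{n,g}=1$, the formula
\[
E_n(z)=\sum_{g\in G}f_{n,g}\,u_gzu_g^*
\]
defines a unital completely positive map $E_n\colon\cZ'\to\cZ'$ which fixes $\cM'(1-e)$ pointwise. For $s\in S$ and a vector $\xi$ with spectral measure $\mu_\xi$ on $\Omega$, we have
\[
\big|\big\langle(E_n(z)-u_sE_n(z)u_s^*)\xi,\xi\big\rangle\big|\leq\|z\|\int_\Omega\sum_{g\in G}\big|m_n^\omega(g)-m_n^{\omega s}(s^{-1}g)\big|\,d\mu_\xi(\omega).
\]
The right hand side tends to zero by dominated convergence. Any point-ultraweak cluster point of $(E_n)$ is therefore a conditional expectation from $\cZ'$ onto $\cM'(1-e)$. As $\cZ'$ is of type I, the claim follows.

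\begin{claim}\label{claim:tiles}
Let $\xi^1,\dots,\xi^m\in e_0\cH_a$, $r\in\N$ and $\varepsilon>0$. There is a sequence $T=(T_i)$ of subsets of $G$ such that each $T_i$ is a union of tiles at pairwise distances greater than $r$, such that $1_T\leq e_0$, and such that
\[
\sum_j\|\xi^j-1_T\xi^j\|^2\leq\varepsilon\sum_j\|\xi^j\|^2.
\]
\end{claim}

Choose bounded representing sequences $(\xi^j_i)_i$ and put $\mu_i(x)=\sum_j\|\xi^j_i(x)\|^2$. For every $D$ we have $\lim_\cU\mu_i(G\setminus P_D)=0$. Let $D_i$ be the largest $D\leq i$ with $\mu_i(G\setminus P_D)\leq1/D$, and let $D_i=1$ if there is none. Then $\lim_\cU D_i=\infty$, and restricting $\xi_i^j$ to $P_{D_i}$ does not change $\xi^j$. We may thus assume that $\mu_i$ is supported in $P_{D_i}$.

For each $i$ and each relator $R$, apply Lemma \ref{lem:tiles} to the restriction of $\mu_i$ to $\{x\in P_{D_i}:R(x)=R\}$. Let $T_i$ and $U_i$ be the unions over all $R$ of the resulting sets. If $D_i\geq20\cdot4^r$, then Lemma \ref{lem:separation} shows that tiles coming from different relators also have distance greater than $r$. The remaining indices $i$ form a $\cU$-null set, and for them we replace $T_i$ by the empty set. Since $T_i\subseteq P_{D_i}$, we have $1_T\leq e_0$.

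By Lemma \ref{lem:tiles}(3) and the triangle inequality, the function $\psi_i$ associated to $1_{U_i}\xi_i^j$ has $\ell^2$-norm at most $C\mu_i(G)$. So $1_U\xi^j$ is tame. It also lies in $\cH_a$, and therefore $1_U\xi^j=0$. The required estimate now follows from Lemma \ref{lem:tiles}(1).

\begin{claim}
The von Neumann algebra $\cM'e$ is injective.
\end{claim}

Let $T$ be as in Claim \ref{claim:tiles}. Consider the bounded sequences $(a_i)$ of operators on $\ell^2(G)$ for which there is $n\in\N$ such that the matrix entry $a_i(x,y)$ vanishes unless $x$ and $y$ lie in the same tile of $T_i$ and $d(x,y)\leq n$. Let $\cF_T$ be the norm closure of this $*$-algebra. Each such sequence is a finite sum $\sum_gf_gu_g$ with $f_g\in\cL$, so $\cF_T$ acts on $e_0\cH_a$ by elements of $e_0\cM e_0$. Since the tiles of $T_i$ are more than $r$ apart, $\cF_T$ contains $1_Tfu_g1_T$ for all $f\in\cL$ and $|g|\leq r$.

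Let $J$ be the disjoint union over $i$ of the sets of tiles of $T_i$. Embed each tile isometrically into its own copy of $F(S)$ in $J\times F(S)$. This identifies $\cF_T$ with a corner of $\ell^\infty(J\times F(S))\rtimes_rF(S)$. This crossed product is nuclear because free groups act amenably on their Stone--\v Cech compactifications \cite[Sec.\,5.1]{BO08}. Hence $\cF_T$ is nuclear, and there is a conditional expectation $E_T$ from $\cB(e_0\cH_a)$ onto the commutant of the image of $\cF_T$. It fixes $(e_0\cM e_0)'$ pointwise.

By Claim \ref{claim:tiles}, we can choose a net of such sequences $T$ with $r\to\infty$ and $1_T\to e_0$ strongly. Let $E$ be a point-ultraweak cluster point of the net $(E_T)$. For $f\in\cL$ and $g\in G$, the bounded net $1_Tfu_g1_T$ converges $*$-strongly to $e_0fu_ge_0$, and eventually it commutes with the range of $E_T$. Hence the range of $E$ commutes with $e_0fu_ge_0$. These elements span a weakly dense subspace of $e_0\cM e_0$, so $E$ is a conditional expectation onto $(e_0\cM e_0)'=\cM'e_0$. Thus $\cM'e_0$ is injective. It is isomorphic to $\cM'e$ because $e$ is the central support of $e_0$.

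\medskip

By the second and fourth claim, $\cM'$ is injective. Hence so is $\cM$, which proves (2).
\end{proof}

\begin{thm}\label{thm:main}
The $C^*$-algebra $C^*_r(G)$ is locally reflexive, and the labelled graphs $\Theta_k$ embed isometrically into the Cayley graph of $G$.
\end{thm}

\begin{proof}
The second statement is (S1). Let $B$ be separable and unital. By Theorem \ref{thm:decomposition}, the representation of $C^*_r(G)\otimes B$ on $\cH_t$ satisfies (E1) and the one on $\cH_a$ satisfies (E2). So the representation on $\cH$ is extendable. It contains every cyclic representation of $C^*_r(G)\otimes B$, and therefore $C^*_r(G)$ is locally reflexive.
\end{proof}

\begin{cor}\label{cor:main}
For a suitable choice of the graphs $\Theta_k$, the group $G$ is torsion-free and $C^*_r(G)$ is simple and locally reflexive, but not exact.
\end{cor}

\begin{proof}
Take the Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$, for large primes $p$, with respect to the generators $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. They are expanders by Selberg's theorem \cite[Ch.\,4]{Lub94}, so their diameters are $O(\log p)$. Their girths are bounded below by a positive multiple of $\log p$ \cite{Mar82}. Thus Theorem \ref{thm:main} applies.

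The group $G$ contains an expander isometrically, so it does not embed coarsely into a Hilbert space. Hence $C^*_r(G)$ is not exact \cite{Oza00}, \cite[Sec.\,5.5]{BO08}. The labelling satisfies the graphical $C(7)$-condition, so $G$ is torsion-free \cite[Thm.\,2.18]{Gru15}. As $G$ is not cyclic, it is acylindrically hyperbolic \cite[Thm.\,1.2]{GS18}. The reduced $C^*$-algebra of a torsion-free acylindrically hyperbolic group is simple \cite{DGO17}.
\end{proof}

For the group of Corollary \ref{cor:main}, the functors $C^*_r(G)\ie-$ and $C^*_r(G)\otimes-$ are different. We finally show that only the regular representation accounts for this.

\begin{prop}\label{prop:ie}
Let $B$ be a unital $C^*$-algebra and let $\pi\times\sigma$ be a representation of $C^*_r(G)\ie B$. If $\pi$ is disjoint from the regular representation, then $\pi\times\sigma$ factors through $C^*_r(G)\otimes B$.
\end{prop}

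\begin{proof}
By functoriality of $\ie$ and injectivity of $\otimes$, we may assume that $B$ is separable. We may also assume that the representation is cyclic. Choose a surjection $C^*(F_\infty)\to B$ and pull $\pi\times\sigma$ back to
\[
C^*_r(G)\ie C^*(F_\infty)=C^*_r(G)\otimes C^*(F_\infty).
\]
The pulled back representation is realized on a subspace $H$ of the ultrapower $\cH$ associated to $C^*(F_\infty)$.

By Theorem \ref{thm:decomposition}(1), the representation of $G$ on $\cH_t$ is contained in a multiple of the regular representation. Since $\pi$ is disjoint from it, we have $H\subseteq\cH_a$. Compression to $H$ is a normal unital completely positive map $\cM\to\sigma(B)'$, and composing it with $C^*_r(G)\to\cM$ gives $\pi$. As $\cM$ is semidiscrete, the map $\pi\colon C^*_r(G)\to\sigma(B)'$ is weakly nuclear. By \cite[Thm.\,3.8.5]{BO08}, $\pi\times\sigma$ is continuous for the minimal norm.
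\end{proof}

\begin{rem}
For the group of Corollary \ref{cor:main}, the uniform Roe algebra $\ell^\infty(G)\rtimes_rG$ is not locally reflexive \cite{Sak20}. This is consistent with Theorem \ref{thm:decomposition}. On $\cH_a$ the theorem controls the von Neumann algebra generated by the whole covariant representation, whereas on $\cH_t$ it only controls the one generated by the group.
\end{rem}

\end{document}
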